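\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dv}{div}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\HS}{\mathrm{HS}}

\title[The inverse nodal problem]{Uniqueness and stability for the inverse nodal problem in arbitrary domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the inverse nodal problem for the Schr\"odinger operator on an arbitrary bounded domain of dimension $n\geq 2$: the nodal sets of the Dirichlet eigenfunctions determine a bounded potential up to an additive constant. Earlier results concern rectangles and boxes. First, we show by Green's formula and a commutator identity that an incorrect potential lowers the average ground state energy of the nodal domains. For smooth domains this gives a stability estimate from the first $N$ nodal sets, with a data term and a tail which decays as $N$ grows. It also gives a reconstruction by concave maximization. Second, on any connected open subset of a closed Riemannian manifold, we determine a density and a potential simultaneously, up to the natural two-parameter ambiguity. The nodal sets may be unlabelled, and a subfamily of density zero may be missing. Finally, we show that very sparse random families of labelled nodal sets determine a continuous potential.
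\end{abstract}

\maketitle

\section{Introduction}

Consider the Dirichlet eigenvalue problem
\begin{equation}\label{main}
-\Delta\phi+V\phi=\lambda\rho\phi\quad\text{in }\Omega,\qquad \phi\in H_0^1(\Omega),
\end{equation}
where $\Omega$ is a bounded connected open set of dimension $n\geq2$, the potential $V$ is real and bounded, and the density $\rho$ is smooth and positive. Let $\lambda_1\leq\lambda_2\leq\cdots$ be the eigenvalues and $\{\phi_j\}$ a real orthonormal basis of corresponding eigenfunctions. The eigenfunctions belong to $C^1(\Omega)$, and their nodal sets are
\[
Z(\phi_j)=\{x\in\Omega:\phi_j(x)=0\}.
\]
The inverse nodal problem is to determine the coefficients from these sets. Neither the eigenvalues nor the amplitudes are given. Replacing $(\rho,V)$ by $(a\rho,V+b\rho)$, with constants $a>0$ and $b\in\mathbb R$, does not change the nodal sets. The question is whether this is the only ambiguity.

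Nodal sets are the places where a vibrating membrane is at rest, and they can be observed directly. McLaughlin \cite{M} proved that the nodal points determine the potential on an interval. Reconstruction and stability in one dimension were developed in \cite{HM89,Yang,LT}. In two dimensions, Hald and McLaughlin \cite{HM96} recovered a sufficiently smooth potential from a selected family of nodal lines, on rectangles whose aspect ratio satisfies a Diophantine condition. Lee and McLaughlin \cite{LM} treated the density of a rectangular membrane, and Karpeshina and McLaughlin \cite{KM} treated the potential in a three-dimensional box. We know of no uniqueness theorem for general domains. This contrasts with inverse spectral problems whose data are eigenvalues and traces of eigenfunctions, for which general results are available \cite{NSU,Iso,FK}.

The proof in \cite{HM96} uses the fact that $\lambda_j$ is the ground state energy of every nodal domain of $\phi_j$. Hence a small nodal domain reveals the value of the potential there. Small nodal domains are produced by perturbing products of sines, which requires the control of small divisors. In a general geometry there are no explicit eigenfunctions to perturb, and the nodal domains need not be small. Indeed, on some three-dimensional manifolds a density one family of eigenfunctions has only two nodal domains each \cite{JZ}.

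Our approach resembles the scheme which Li, Yao and Zhao \cite{LYZ} used for an inverse source problem. They obtain one relation between the unknown and the data at each eigenvalue, by applying Green's formula with an eigenfunction that vanishes on the boundary. They control the eigenfunctions by a commutator identity in the manner of Rellich \cite{Re} and Hassell--Tao \cite{HT}. They then sum over the first $N$ eigenvalues by Weyl's law. Our argument has analogues of these three steps, with the nodal set in the role of the boundary, and the form of our stability estimate is modelled on theirs; their analytic continuation step is not needed. If two potentials have the same nodal sets, Green's formula and summation show that their difference $q$ is almost constant with respect to $\phi_j^2\,{\rm d}x$ for most $j$. The commutator identity then forces $\nabla q=0$. The underlying principle, that diagonal matrix elements see only the part of an observable which is invariant under the geodesic flow, comes from quantum ergodicity \cite{Sh,CdV}. However, we make no dynamical assumption, and we use no information on the size or the number of the nodal domains.

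Section \ref{const} treats smooth Euclidean domains with $\rho=1$. It contains the stability estimate (Theorem \ref{stab}) and the reconstruction (Corollary \ref{rec}). Section \ref{var} treats arbitrary domains in manifolds and an unknown density. It contains the main uniqueness result (Theorem \ref{uniq}) and the result on sparse data (Theorem \ref{sparse}). Section \ref{con} lists some remaining questions.

\section{Stability with constant density}\label{const}

Throughout this section $\Omega\subset\mathbb R^n$ is a bounded connected domain with smooth boundary, and $\rho=1$. Let $H_i=-\Delta+V_i$, $i=1,2$, where $\|V_i\|_{L^\infty}\leq M$ and $M\geq1$. The eigenpairs of $H_1$ and $H_2$, in increasing order, are $\{\lambda_j,\phi_j\}$ and $\{\mu_j,\psi_j\}$. We write $a\lesssim b$ if $a\leq Cb$ with $C$ depending only on $\Omega$ and $M$, and $\|\cdot\|$ for the $L^2$ norm. For a real function $f$, set $\av{f}_j=\int_\Omega f\phi_j^2\,{\rm d}x$ and
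\begin{equation}\label{vardef}
\Var_j(f)=\min_{c\in\mathbb R}\av{(f-c)^2}_j=\sum_{k\neq j}\Big(\int_\Omega f\phi_j\phi_k\,{\rm d}x\Big)^2 .
\end{equation}

\subsection{Spectral estimates}

We first recall some standard facts \cite{Kac,Da}. Let $p_t$ and $p_t^0$ be the Dirichlet heat kernels of $H_1$ and $-\Delta$. Let $\gamma_t(x)=(4\pi t)^{-n/2}e^{-|x|^2/4t}$ and $d(x)={\rm dist}(x,\partial\Omega)$. The maximum principle gives
\begin{equation}\label{heat}
\begin{gathered}
0\leq e^{-Mt}p_t^0\leq p_t\leq e^{Mt}p_t^0,\\
0\leq\gamma_t(w-x)-p_t^0(w,x)\leq\sup_{0<t'\leq t}(4\pi t')^{-n/2}e^{-d(x)^2/4t'}.
\end{gathered}
\end{equation}
Taking $t=1/E$, we obtain
\begin{equation}\label{point}
\sum_{\lambda_j\leq E}\phi_j(x)^2\lesssim E^{n/2},\qquad x\in\Omega,\quad E\geq1 .
\end{equation}
The same bound holds for $H_2$. By Weyl's law, $\lambda_N$ is comparable to $N^{2/n}$ for large $N$. By \eqref{heat} and Karamata's Tauberian theorem, we have the local Weyl law
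\begin{equation}\label{weyl0}
\lim_{N\to\infty}\frac1N\sum_{j\leq N}\av{f}_j=\frac1{|\Omega|}\int_\Omega f\,{\rm d}x,\qquad f\in L^\infty(\Omega).
\end{equation}
Functions vanishing on $\partial\Omega$ satisfy $\|\nabla u\|_{L^\infty}^2\lesssim\|u\|_{L^\infty}\|\Delta u\|_{L^\infty}$ \cite[Lemma A.2]{BBH}. Hence \eqref{point} implies
\begin{equation}\label{grad}
\|\nabla\phi_j\|_{L^\infty}\lesssim E^{(n+2)/4},\qquad \lambda_j\leq E,\quad E\geq1.
\end{equation}

The following commutator estimate shows that a multiplication operator which is almost diagonal in the basis $\{\phi_j\}$ is almost constant.

\begin{lemma}\label{comm}
There is $E_0=E_0(\Omega,M)$ such that, for all $E\geq E_0$ and all real $q\in H^1(\Omega)\cap L^\infty(\Omega)$ with mean zero,
\[
\|q\|^2\lesssim E^{-n/2}\sum_{\lambda_j\leq E}\Var_j(q)+E^{-1}\|\nabla q\|^2 .
\]
\end{lemma}

\begin{proof}
Let $L\geq 8n$ be a constant to be fixed at the end. Put $t=L/E$ and $h=L\sqrt t$, and take $E$ so large that $h\leq1$. Until $L$ is fixed, the implicit constants do not depend on it.

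By Bogovski\u{\i}'s theorem \cite{Bo}, there is a vector field $X_0\in H_0^1(\Omega;\mathbb R^n)$ with $\dv X_0=q$ and $\|X_0\|_{H^1}\lesssim\|q\|$. Multiply $X_0$ by $\min\{1,(d/h-2)_+\}$ and mollify at a scale smaller than $h$. By Hardy's inequality $\|X_0/d\|\lesssim\|\nabla X_0\|$, the resulting smooth field $X$ satisfies
\[
{\rm supp}\,X\subset\Omega_h:=\{x\in\Omega:d(x)\geq h\},\qquad \|X\|_{H^1}\lesssim\|q\|,\qquad\|X-X_0\|\lesssim h\|q\|.
\]
An integration by parts gives
\begin{equation}\label{divX}
\int_\Omega q\dv X\,{\rm d}x=\|q\|^2+O\big(h\|q\|\|\nabla q\|\big).
\end{equation}

Let $\chi$ be smooth, supported in the unit ball, and equal to $1$ on the ball of radius $1/2$. In the variables $z=(x+y)/2$ and $v=x-y$, define
\[
G(x,y)=\big(X(z)\cdot v\big)\chi(v/h).
\]
Then $G\in C_0^\infty(\Omega\times\Omega)$. Since $\Delta_x-\Delta_y=2\nabla_z\cdot\nabla_v$, the commutator of $H_1$ with the integral operator $G$ has the kernel
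\[
T(x,y)=-2\nabla_z\cdot\nabla_vG+\big(V_1(x)-V_1(y)\big)G .
\]
With $Y=|X|+|\nabla X|$, we have on $\mathbb R^{2n}$
\begin{equation}\label{Tb}
|T|\lesssim Y(z)\mathbf 1_{|v|\leq h},\qquad |T+2\dv X(z)|\lesssim Y(z)\big(h+\mathbf 1_{|v|>h/2}\big).
\end{equation}
We evaluate in two ways the quantity
\[
I=\iiint q(w)p_t(w,x)p_t(w,y)T(x,y)\,{\rm d}w\,{\rm d}x\,{\rm d}y=\sum_{j,k}e^{-t(\lambda_j+\lambda_k)}q_{jk}T_{jk},
\]
where the subscripts denote matrix elements in the basis $\{\phi_j\}$.

Since $T_{jk}=(\lambda_j-\lambda_k)G_{jk}$, the terms with $j=k$ vanish. Moreover, $\|T\|\lesssim h^{n/2}\|q\|$ by \eqref{Tb}, and
\[
\sum_{\lambda_j>E}e^{-2t\lambda_j}\Var_j(q)\leq e^{-tE}\int_\Omega q(x)^2p_t(x,x)\,{\rm d}x\lesssim e^{-L}t^{-n/2}\|q\|^2 .
\]
The Cauchy--Schwarz inequality and \eqref{vardef} now give
\begin{equation}\label{Iup}
|I|\lesssim h^{n/2}\|q\|\Big(\sum_{\lambda_j\leq E}\Var_j(q)\Big)^{1/2}+L^{n/2}e^{-L/2}\|q\|^2 .
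\end{equation}

On the other hand, $d(x),d(y)\geq h/2$ on the support of $T$. Since $L^2\geq8n$, the function $(t')^{-n/2}e^{-h^2/16t'}$ increases on $(0,t]$. Thus \eqref{heat} yields, on that support,
\begin{multline*}
|p_t(w,x)p_t(w,y)-\gamma_t(w-x)\gamma_t(w-y)|\\
\lesssim t\gamma_t(w-x)\gamma_t(w-y)+t^{-n/2}e^{-L^2/16}\big(\gamma_t(w-x)+\gamma_t(w-y)\big).
\end{multline*}
Note that $\gamma_t(w-x)\gamma_t(w-y)=\gamma_{t/2}(w-z)\gamma_{2t}(v)$. Extend $q$ by zero and apply Young's inequality for each fixed $v$. This shows that replacing both heat kernels in $I$ by Gaussians causes an error $O\big((t+L^ne^{-L^2/16})\|q\|^2\big)$. Using the second bound in \eqref{Tb} and $\int_{|v|>h/2}\gamma_{2t}\,{\rm d}v\lesssim L^{-2}$, we arrive at
\[
I=-2\int(\gamma_{t/2}*q)\dv X\,{\rm d}z+O\big((h+L^{-1})\|q\|^2\big).
\]
For $|a|<h$ we have $\|q(\cdot-a)-q\|_{L^2(\Omega_h)}\leq h\|\nabla q\|$. Therefore
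\[
\|\gamma_{t/2}*q-q\|_{L^2(\Omega_h)}\lesssim h\|\nabla q\|+L^{-2}\|q\|,
\]
and \eqref{divX} gives
\begin{equation}\label{Ilow}
\big|I+2\|q\|^2\big|\lesssim(h+L^{-1})\|q\|^2+h\|q\|\|\nabla q\|.
\end{equation}
Fix $L$, and then $E_0$, so large that the multiples of $\|q\|^2$ on the right of \eqref{Iup} and \eqref{Ilow} can be absorbed. Since $h=L^{3/2}E^{-1/2}$, the lemma follows.
\end{proof}

The next lemma bounds the averaged error of first order perturbation theory. It needs no separation of the eigenvalues.

\begin{lemma}\label{trace}
Let $q=V_2-V_1$. For $E\geq1$,
\[
\sum_j(E-\lambda_j)_+\big(\lambda_j+\av{q}_j-\mu_j\big)\lesssim E^{n/2}\|q\|^2 .
\]
\end{lemma}

\begin{proof}
Let $B_i=(E-H_i)_+$ and $D=B_2-B_1$, and let $P_i$ be the spectral projection of $H_i$ on $(-\infty,E]$. These operators have finite rank. Since $B_2\geq0$ and $E-H_1\leq B_1$,
\[
\tr B_2^2=\tr\big((E-H_1-q)B_2\big)\leq\tr(B_1B_2)-\tr(qB_2).
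\]
In terms of the Hilbert--Schmidt norm, this reads
\begin{equation}\label{tr1}
\tr B_2^2-\tr B_1^2+2\tr(qB_1)\leq-\|D\|_{\HS}^2-2\tr(qD).
\end{equation}
The identity $D=P_1D+(1-P_1)DP_2$ gives
\[
|\tr(qD)|\leq\|D\|_{\HS}\big(\|qP_1\|_{\HS}+\|qP_2\|_{\HS}\big).
\]
Hence the right side of \eqref{tr1} is at most $(\|qP_1\|_{\HS}+\|qP_2\|_{\HS})^2$, which is $\lesssim E^{n/2}\|q\|^2$ by \eqref{point}. By convexity,
\[
(E-\mu_j)_+^2-(E-\lambda_j)_+^2\geq2(E-\lambda_j)_+(\lambda_j-\mu_j).
\]
Thus the left side of \eqref{tr1} is at least twice the sum in the statement.
\end{proof}

\subsection{Inverse problem}

We now bring in the nodal sets through Green's formula. Part (i) below is the classical inequality of Jacobi and Picone.

\begin{lemma}\label{green}
Let $\phi$ be a real Dirichlet eigenfunction of $-\Delta+V$ with eigenvalue $\lambda$.
\begin{itemize}
\item[(i)] For all $f\in H_0^1(\Omega\setminus Z(\phi))$, we have $\int(|\nabla f|^2+(V-\lambda)f^2)\,{\rm d}x\geq0$.
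\item[(ii)] Let $\tau\geq0$, let $Z\subset\Omega$ be a relatively closed set on which $|\phi|\leq\tau$, and let $u=(|\phi|-\tau)_+$. For every Lipschitz function $\eta$, we have $\eta u\in H_0^1(\Omega\setminus Z)$ and
\[
\int\big(|\nabla(\eta u)|^2+(V-\lambda)\eta^2u^2\big){\rm d}x=\int|\nabla\eta|^2u^2\,{\rm d}x+\tau\int(\lambda-V)\eta^2u\,{\rm d}x .
\]
\end{itemize}
\end{lemma}

\begin{proof}
For $f\in C_0^\infty(\Omega\setminus Z(\phi))$, test the equation with $f^2/\phi$. The integral in (i) becomes $\int\phi^2|\nabla(f/\phi)|^2\,{\rm d}x\geq0$. Then (i) follows by density.

For $\tau'>\tau$, let $u'=(|\phi|-\tau')_+\in H_0^1(\Omega)$, and choose $v_k\in C_0^\infty(\Omega)$ converging to $u'$ in $H^1$. The functions $\min\{u',(v_k)_+\}$ have compact support in $\Omega\setminus Z$ and converge to $u'$ in $H^1$. Letting $\tau'\downarrow\tau$ shows that $u$, and hence $\eta u$, belongs to $H_0^1(\Omega\setminus Z)$. Testing the equation with $\eta^2u\,{\rm sgn}\,\phi\in H_0^1(\Omega)$ gives
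\[
\int\nabla u\cdot\nabla(\eta^2u)\,{\rm d}x=\int(\lambda-V)\eta^2(u^2+\tau u)\,{\rm d}x .
\]
It remains to use $|\nabla(\eta u)|^2=\nabla u\cdot\nabla(\eta^2u)+|\nabla\eta|^2u^2$.
\end{proof}

For a relatively closed set $Z\subsetneq\Omega$ and a real $W\in L^\infty(\Omega)$, define
\[
e(Z,W)=\inf\Big\{\int\big(|\nabla f|^2+Wf^2\big){\rm d}x:\ f\in C_0^\infty(\Omega\setminus Z),\ \|f\|=1\Big\}.
\]
Lemma \ref{green}, with $\tau=0$ and $\eta=1$, shows that
\begin{equation}\label{ground}
e(Z(\phi),V)=\lambda .
\end{equation}

\begin{lemma}\label{one}
Suppose that $q=V_2-V_1\in H^1(\Omega)$, that $|\phi_j|\leq\tau$ on $Z$ for some $\tau\geq0$, and that $c=e(Z,V_2)-\lambda_j$ satisfies $|c|\leq2M$. Then, for $0<s\leq1/(4M)$,
\[
s\Var_j(q)\leq\av{q}_j-c+s^2\av{|\nabla q|^2}_j+C(1+|\lambda_j|)\tau,
\]
where $C$ depends only on $\Omega$ and $M$.
\end{lemma}

\begin{proof}
Let $\zeta=q-c$, so that $|\zeta|\leq4M$, and let $u=(|\phi_j|-\tau)_+$. Use $\eta u$ as a trial function for $e(Z,V_2)$. Lemma \ref{green}(ii) gives
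\[
0\leq\int\big(|\nabla\eta|^2+\zeta\eta^2\big)u^2\,{\rm d}x+\tau\int(\lambda_j-V_1)\eta^2u\,{\rm d}x .
\]
Since $0\leq\phi_j^2-u^2\leq2\tau|\phi_j|$, it follows that
\[
0\leq\av{|\nabla\eta|^2+\zeta\eta^2}_j+C(1+|\lambda_j|)\tau\|\eta\|_{L^\infty}^2 .
\]
As $\phi_j$ is bounded, this extends by approximation to $\eta\in H^1\cap L^\infty$. For $\eta=1-s\zeta$, the first term equals
\[
s^2\av{|\nabla q|^2}_j+\av{\zeta}_j-2s\av{\zeta^2}_j+s^2\av{\zeta^3}_j .
\]
The claim follows from $s|\zeta|\leq1$ and $\Var_j(q)\leq\av{\zeta^2}_j$.
\end{proof}

We remove the additive constant by working in the class
\[
\mathcal C_M=\Big\{V\in H^1(\Omega;\mathbb R):\ \|V\|_{L^\infty}\leq M,\ \int_\Omega V\,{\rm d}x=0\Big\}.
\]
Let $\epsilon_j$ be the Hausdorff distance between $Z(\phi_j)\cup\partial\Omega$ and $Z(\psi_j)\cup\partial\Omega$.

\begin{theorem}\label{stab}
There is $N_0=N_0(\Omega,M)$ such that, for all $V_1,V_2\in\mathcal C_M$ and $N\geq N_0$,
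\begin{equation}\label{stab1}
\|V_1-V_2\|^2\lesssim N^{\frac12+\frac5n}\,\epsilon+N^{-\frac2n}\|\nabla(V_1-V_2)\|^2,\qquad \epsilon=\frac1N\sum_{j=1}^N\epsilon_j .
\end{equation}
If also $\|V_1-V_2\|_{H^m(\Omega)}\leq Q$ for an integer $m\geq1$, then
\begin{equation}\label{stab2}
\|V_1-V_2\|^2\leq C(\Omega,M,m)\Big(N^{\frac12+\frac5n}\,\epsilon+\frac{Q^2}{N^{2m/n}}\Big).
\end{equation}
\end{theorem}

\begin{proof}
Let $q=V_2-V_1$ and $E=\lambda_N$. For $j\leq N$ we apply Lemma \ref{one} with $Z=Z(\psi_j)$. By \eqref{ground} we have $c=\mu_j-\lambda_j$, and $|c|\leq2M$ by the min-max principle. By \eqref{grad} we may take $\tau=CE^{(n+2)/4}\epsilon_j$.

Multiply the resulting inequalities by $E^{-n/2}(1-\lambda_j/E)_+$ and sum. The factor $(1-\lambda_j/E)_+$ vanishes for $j\geq N$, is at most $2$, and is at least $1/2$ for $\lambda_j\leq E/2$. Lemma \ref{trace} and \eqref{point} give
\[
sE^{-n/2}\sum_{\lambda_j\leq E/2}\Var_j(q)\lesssim E^{-1}\|q\|^2+s^2\|\nabla q\|^2+E^{1+\frac{n+2}4}\epsilon .
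\]
Take $s=K/E$, where $K\geq1$ and $E\geq4MK$. By Lemma \ref{comm} at the energy $E/2$,
\[
\|q\|^2\lesssim K^{-1}\|q\|^2+KE^{-1}\|\nabla q\|^2+E^{\frac{n+10}4}\epsilon .
\]
Fix $K$ so large that the first term can be absorbed, and then choose $N_0$. Since $E$ is comparable to $N^{2/n}$, this proves \eqref{stab1}. Finally, \eqref{stab2} follows from the interpolation inequality $\|\nabla q\|\leq C\|q\|^{1-1/m}\|q\|_{H^m}^{1/m}$ and Young's inequality.
\end{proof}

The right side of \eqref{stab2} contains a data term and a tail which decays as more nodal sets are used. For $n=3$ the tail has the same order as the spectral tail of an $H^m$ source in \cite{LYZ}. When $\epsilon=0$, the estimate \eqref{stab1} is homogeneous in $V_1-V_2$. Consequently, finitely many nodal sets determine a potential in $\mathcal C_M$ which lies in a known finite dimensional subspace of $H^1(\Omega)$.

The same lemmas give a reconstruction that uses only the nodal sets.

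\begin{corollary}\label{rec}
Let $\mathcal K=\{W\in\mathcal C_M:\|\nabla W\|\leq Q\}$ and $V_1\in\mathcal K$. The functional $W\mapsto\sum_{j\leq N}e(Z(\phi_j),W)$ is concave and attains its maximum on $\mathcal K$. Any sequence of maximizers $W_N$ converges to $V_1$ in $L^2(\Omega)$.
\end{corollary}

\begin{proof}
Each $e(Z,\cdot)$ is an infimum of affine functions which are continuous on $L^2$, and $\mathcal K$ is compact in $L^2$. This gives concavity and existence.

Let $q=W_N-V_1$ and $c_j=e(Z(\phi_j),W_N)-\lambda_j$. By \eqref{ground} and maximality, $|c_j|\leq2M$ and $\sum_{j\leq N}c_j\geq0$. Lemma \ref{one} with $\tau=0$, together with \eqref{point}, gives
\[
\frac sN\sum_{j\leq N}\Var_j(q)\leq\frac1N\sum_{j\leq N}\av{q}_j+Cs^2Q^2 .
\]
The convergence in \eqref{weyl0} is uniform on $\mathcal K$, by \eqref{point} and compactness. Hence the first term on the right tends to zero. Letting $N\to\infty$ and then $s\to0$, we get $N^{-1}\sum_{j\leq N}\Var_j(q)\to0$. Lemma \ref{comm} with $E=\lambda_N/2$ shows that $\|q\|\to0$.
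\end{proof}

\section{Uniqueness with variable density}\label{var}

From now on, $\Omega$ is any nonempty connected open subset of a smooth closed Riemannian manifold $(\mathcal M,g)$ of dimension $n\geq2$. We allow $\Omega=\mathcal M$ and assume nothing about $\partial\Omega$. Every bounded Euclidean domain is included, since it embeds in a flat torus. In \eqref{main}, $\Delta$ is the Laplace--Beltrami operator, $V\in L^\infty(\Omega;\mathbb R)$, and $\rho\in C^\infty(\mathcal M)$ is positive.

Let $\{\lambda_j,\phi_j\}$ and $\{\mu_j,\psi_j\}$ be the eigenpairs for $(\rho_1,V_1)$ and $(\rho_2,V_2)$, in increasing order and orthonormal with the weights $\rho_1$ and $\rho_2$. We write
\[
\av{f}_j=\int_\Omega f\phi_j^2\rho_1\,{\rm d}x,\qquad\av{f}_j'=\int_\Omega f\psi_j^2\rho_2\,{\rm d}x,
\]
and $\Var_j(f)=\min_c\av{(f-c)^2}_j$. Constants may now depend on all the coefficients.

\subsection{Spectral estimates}

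Let $H=\rho_1^{-1}(-\Delta+V_1)$. The heat kernel of $H$ agrees with the one for $V_1=0$ up to factors $e^{\pm Ct}$. The latter is bounded by the heat kernel on $\mathcal M$, and is asymptotic to it on the diagonal of $\Omega$ as $t\to0$. Dominated convergence and Karamata's theorem therefore give the local Weyl law
\begin{equation}\label{weyl}
\lim_{E\to\infty}E^{-n/2}\sum_{\lambda_j\leq E}\av{f}_j=C_n\int_\Omega f\rho_1^{n/2}\,{\rm d}x,\qquad f\in L^\infty(\Omega),
\end{equation}
where $C_n>0$ depends only on $n$. Let $F(s,x)$ be continuous on $\mathbb R\times\mathcal M$ and vanish for large positive $s$. Approximation by step functions of $s$ yields
\begin{equation}\label{weyl2}
\lim_{E\to\infty}E^{-n/2}\sum_j\av{F(\lambda_j/E,\cdot)}_j=C_n\int_\Omega\int_0^\infty F(s,x)\,{\rm d}(s^{n/2})\,\rho_1^{n/2}\,{\rm d}x .
\end{equation}
The corresponding formulas hold for $(\rho_2,V_2)$.

The following qualitative form of Lemma \ref{comm} requires no regularity.

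\begin{lemma}\label{comm2}
Let $q\in L^\infty(\Omega;\mathbb R)$. If
\[
\liminf_{E\to\infty}E^{-n/2}\sum_{\lambda_j\leq E}\Var_j(q)=0,
\]
then $q$ is constant.
\end{lemma}

\begin{proof}
Let $U\Subset\Omega$ be a coordinate ball and $a\in C_0^\infty(T^*U)$. Choose $\chi\in C_0^\infty(U)$ equal to $1$ near the projection of ${\rm supp}\,a$. Set
\[
p=|\xi|_g^2/\rho_1,\qquad b=\{p,a\},\qquad G=a(x,hD)\chi,\qquad B=b(x,hD)\chi .
\]
Denote the trace norm by $\|\cdot\|_1$. The semiclassical calculus \cite{DS} gives, as $h\to0$,
\[
\|{\rm i}h[H,G]-B\|_1=O(h^{1-n}),\qquad\|B\|_{\HS}=O(h^{-n/2}),\qquad\|h^2HB\|_1=O(h^{-n}).
\]
Here the potential is treated simply as a bounded operator, using $\|G\|_1+\|B\|_1=O(h^{-n})$. Integrating the kernel over the diagonal gives $\tr(qB)=(2\pi h)^{-n}\iint qb\,{\rm d}x\,{\rm d}\xi$.

Define a bounded operator $S$ by $S\phi_j=\av{q}_j\phi_j$, and let $K=q-S$. Then $\|K\|\leq2\|q\|_{L^\infty}$ and $\|K\phi_j\|^2=\Var_j(q)$. The diagonal matrix elements of $[H,G]$ vanish, so $\tr(S[H,G])=0$. Hence $\tr(qB)=\tr(KB)+O(h^{1-n})$. If $P$ is the spectral projection of $H$ on $(-\infty,E]$, then splitting $K=KP+K(1-P)$ gives
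\[
|\tr(KB)|\leq\Big(\sum_{\lambda_j\leq E}\Var_j(q)\Big)^{1/2}\|B\|_{\HS}+\|K\|E^{-1}\|HB\|_1 .
\]
Fix $L>0$, put $h^2=L/E$, and let $E\to\infty$ along a sequence realizing the lower limit. We obtain $|\iint qb\,{\rm d}x\,{\rm d}\xi|\leq C/L$, with $C$ independent of $L$. Therefore
\[
\iint q\,\{p,a\}\,{\rm d}x\,{\rm d}\xi=0 .
\]

Now take $a=-(X(x)\cdot\xi)\,\theta'(p)$, where $X\in C_0^\infty(U;\mathbb R^n)$ and $\theta\in C_0^\infty(\mathbb R)$ is nonnegative with $\theta(0)>0$. Integrating by parts in $\xi$, we find in the given coordinates
\[
\int\{p,a\}\,{\rm d}\xi=\dv_x\int a\,\partial_\xi p\,{\rm d}\xi=\dv(wX),\qquad w(x)=\int\theta(p(x,\xi))\,{\rm d}\xi .
\]
The function $w$ is smooth and positive, and $X$ is arbitrary. Thus $\nabla q=0$ in $U$ in the sense of distributions. Since $\Omega$ is connected, $q$ is constant.
\end{proof}

\subsection{Inverse problem}

The proof of Lemma \ref{green} used neither the smoothness of $\partial\Omega$ nor the Euclidean structure. The lemma therefore holds here, with $V-\lambda\rho$ in place of $V-\lambda$. We define $e(Z,W)$ as before, with the normalization $\int f^2\rho_1\,{\rm d}x=1$. Then \eqref{ground} holds for eigenfunctions with density $\rho_1$.

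The next lemma says that an incorrect potential lowers the nodal energies, on average, by a fixed amount below their first order values.

\begin{lemma}\label{gap}
Let $q=(V_2-V_1)/\rho_1$, $A=\|q\|_{L^\infty}$, and
\[
\delta_j=\lambda_j+\av{q}_j-e(Z(\phi_j),V_2).
\]
Then $0\leq\delta_j\leq2A$. If $q$ is not constant, then
\[
\liminf_{E\to\infty}E^{-n/2}\sum_{\lambda_j\leq E}\delta_j>0 .
\]
\end{lemma}

\begin{proof}
Let $c_j=e(Z(\phi_j),V_2)-\lambda_j$. By \eqref{ground}, $|c_j|\leq A$. Using the trial function $\eta|\phi_j|$ and Lemma \ref{green}(ii), we see that the quadratic form
\[
Q_j(\eta)=\int|\nabla\eta|^2\phi_j^2\,{\rm d}x+\av{(q-c_j)\eta^2}_j
\]
is nonnegative on Lipschitz functions. Since $Q_j(1)=\delta_j$, the first claim follows.

Let $\eta\in C^\infty(\mathcal M)$. The Cauchy--Schwarz inequality for $Q_j$, applied to $1$ and $\eta-c_j$, gives $|\av{(q-c_j)(\eta-c_j)}_j|\leq C_\eta\delta_j^{1/2}$, with $C_\eta$ independent of $j$. Hence
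\[
\Var_j(q)\leq\av{(q-c_j)^2}_j\leq C_\eta\delta_j^{1/2}+2A\av{|q-\eta|}_j .
\]
Suppose that the lower limit in the statement is zero. Summing and using \eqref{weyl}, we get
\[
\liminf_{E\to\infty}E^{-n/2}\sum_{\lambda_j\leq E}\Var_j(q)\leq C\|q-\eta\|_{L^1(\Omega)},
\]
with $C$ independent of $\eta$. The right side can be made arbitrarily small, so $q$ is constant by Lemma \ref{comm2}.
\end{proof}

We come to the main result. A set $J\subset\mathbb N$ has upper density one if $\limsup_{N\to\infty}\#(J\cap[1,N])/N=1$.

\begin{theorem}\label{uniq}
Let $J\subset\mathbb N$ have upper density one, and let $\sigma:J\to\mathbb N$ be injective. Suppose that
\[
Z(\phi_j)=Z(\psi_{\sigma(j)}),\qquad j\in J .
\]
Then there are constants $a>0$ and $b\in\mathbb R$ such that
\[
\rho_2=a\rho_1,\qquad V_2=V_1+b\rho_1\qquad\text{a.e. in }\Omega .
\]
\end{theorem}

\begin{proof}
Let $J_E=\{j\in J:\lambda_j\leq E\}$. By \eqref{weyl} with $f=1$, there is a sequence $E\to\infty$ along which only $o(E^{n/2})$ of the indices with $\lambda_j\leq E$ lie outside $J$. All limits in $E$ below are taken along this sequence.

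We first determine the density. Let $m=\rho_2/\rho_1$. Since $\sigma$ is injective, $\mu_{\sigma(j)}\to\infty$. After removing finitely many indices from $J$, we may assume that $\lambda_j$ and $\mu_{\sigma(j)}$ are positive. Set $r_j=\lambda_j/\mu_{\sigma(j)}$. Apply Lemma \ref{green}(i) to $\psi_{\sigma(j)}$ with $f=\eta|\phi_j|$, and then Lemma \ref{green}(ii) to $\phi_j$. This gives
\begin{equation}\label{dens}
\av{(m-r_j)\eta^2}_j\leq\frac1{\mu_{\sigma(j)}}\int\big(|\nabla\eta|^2+(V_2-V_1)\eta^2\big)\phi_j^2\,{\rm d}x .
\end{equation}
Taking $\eta=1$ yields $r_j\geq\min m-o(1)$. Exchanging the two operators yields $r_j\leq\max m+o(1)$. Thus all $r_j$ and all values of $m$ lie in some interval $[\alpha,\beta]\subset(0,\infty)$. Taking $\eta=(m-r_j)_+$ in \eqref{dens} shows that $\av{(m-r_j)_+^3}_j\to0$. Hence
\begin{equation}\label{oneside}
\sum_{j\in J_E}\av{(m-r_j)_+}_j=o(E^{n/2}).
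\end{equation}

The other sign is controlled by counting eigenvalues. Let $F(s)=(1-\beta s)_+$. By \eqref{weyl2} for both operators, and since $m^{n/2}\rho_1^{n/2}=\rho_2^{n/2}$,
\[
\sum_{j\in J_E}F\Big(\frac{\lambda_j}{Er_j}\Big)\leq\sum_kF\Big(\frac{\mu_k}E\Big)=\sum_j\Big\langle F\Big(\frac{\lambda_j}{Em}\Big)\Big\rangle_j+o(E^{n/2}).
\]
The terms of the last sum vanish for $\lambda_j>E$, so it can be restricted to $J_E$ with an error $o(E^{n/2})$. In other words,
\[
\sum_{j\in J_E}\av{d_j}_j\leq o(E^{n/2}),\qquad d_j=F\Big(\frac{\lambda_j}{Er_j}\Big)-F\Big(\frac{\lambda_j}{Em}\Big).
\]
Since $F$ is nonincreasing and Lipschitz, $d_j\geq-C(m-r_j)_+$. By \eqref{oneside}, it follows that $\sum_{j\in J_E}\av{|d_j|}_j=o(E^{n/2})$. If $\lambda_j\leq\alpha E/\beta$, then
\[
|d_j|=\frac{\beta\lambda_j}{E}\,\frac{|m-r_j|}{mr_j}.
\]
For fixed $\varepsilon>0$, the sum of $\Var_j(m)$ over $\varepsilon E<\lambda_j\leq\alpha E/\beta$ is therefore $o(E^{n/2})$. Only $O((\varepsilon E)^{n/2})$ indices satisfy $\lambda_j\leq\varepsilon E$. Letting $\varepsilon\to0$, we obtain
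\[
\sum_{\lambda_j\leq\alpha E/\beta}\Var_j(m)=o(E^{n/2}).
\]
By Lemma \ref{comm2}, $m$ is a constant $a$ in $\Omega$.

Next we determine the potential. After rescaling $\mu_k$ and $\psi_k$, we may assume that $\rho_2=\rho_1$. Let $q$, $A$ and $\delta_j$ be as in Lemma \ref{gap}. For $j\in J$, \eqref{ground} gives $e(Z(\phi_j),V_2)=\mu_{\sigma(j)}$. The inequality $\delta_j\geq0$, and the same inequality with the operators exchanged, then read
\[
\av{q}'_{\sigma(j)}\leq\mu_{\sigma(j)}-\lambda_j\leq\av{q}_j .
\]
In particular, $\sigma(J_E)$ is contained in $\{k:\mu_k\leq E+A\}$. By injectivity and \eqref{weyl}, it omits only $o(E^{n/2})$ elements of this set. Applying \eqref{weyl} to both operators, we get
\[
\sum_{j\in J_E}\delta_j\leq\sum_{j\in J_E}\big(\av{q}_j-\av{q}'_{\sigma(j)}\big)=o(E^{n/2}).
\]
The indices outside $J$ also contribute $o(E^{n/2})$, since $\delta_j\leq2A$. By Lemma \ref{gap}, $q$ is a constant $b$.
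\end{proof}

If the nodal sets are labelled by their position in the spectrum, far fewer of them are needed.

\begin{theorem}\label{sparse}
Fix $\rho_1$, $V_1$ and the basis $\{\phi_j\}$. Let $1\geq\pi_1\geq\pi_2\geq\cdots\geq0$ with $\sum\pi_j=\infty$. Form a random set $J$ by including each $j$ independently with probability $\pi_j$. Then almost surely the following holds. For every $V_2$ with $V_2-V_1\in C(\overline\Omega)$ and every ordered eigenbasis $\{\psi_j\}$ for $(\rho_1,V_2)$, if $Z(\psi_j)=Z(\phi_j)$ for all $j\in J$, then $(V_2-V_1)/\rho_1$ is constant.
\end{theorem}

\begin{proof}
Write $V_2=V_1+q\rho_1$ and $\omega_j(q)=\mu_j-e(Z(\phi_j),V_2)$. By \eqref{ground}, $\omega_j(q)=0$ whenever $Z(\psi_j)=Z(\phi_j)$. The variational characterizations give $|\omega_j(q)-\omega_j(\tilde q)|\leq2\|q-\tilde q\|_{L^\infty}$, and $\omega_j(0)=0$.

Since $\psi_1,\dots,\psi_N$ are orthonormal, the sum of their energies for $H$ is at least $\sum_{j\leq N}\lambda_j$. Thus $\sum_{j\leq N}\mu_j\geq\sum_{j\leq N}(\lambda_j+\av{q}_j')$, and \eqref{weyl} gives
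\[
\sum_{j\leq N}\omega_j(q)\geq\sum_{j\leq N}\big(\delta_j+\av{q}'_j-\av{q}_j\big)=\sum_{j\leq N}\delta_j+o(N).
\]
Let $q$ be nonconstant. By Lemma \ref{gap}, the averages of the bounded sequence $\omega_j(q)$ have a positive lower limit. Hence there are $\kappa>0$ and a set $I_q\subset\mathbb N$ of positive lower density on which $\omega_j(q)\geq3\kappa$. It follows that $\omega_j(\tilde q)>0$ for all $j\in I_q$ and all $\tilde q$ in the ball $\|\tilde q-q\|_{L^\infty}<\kappa$.

As $C(\overline\Omega)$ is separable, countably many such balls cover its nonconstant elements. Summation by parts shows that $\sum_{j\in I_q}\pi_j=\infty$. By the Borel--Cantelli lemma, $J$ almost surely meets each of the countably many corresponding sets $I_q$. This proves the theorem.
\end{proof}

For example, if $\pi_j=1/(j\log j)$ for large $j$, then about $\log\log N$ of the first $N$ nodal sets are used.

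Some condition on $J$ is necessary in these theorems. Let $\Omega$ be a box with simple Dirichlet spectrum whose first side is $(0,\pi)$, and let $\rho=1$. Take $V_1=0$ and $V_2=\varepsilon\cos(2Kx_1)$ with $K=N!$. For $k\leq N$, the function $V_2$ is even about every multiple of $\pi/k$. The one-dimensional ground state on $(0,\pi/k)$ therefore extends by odd reflections to the $k$th eigenfunction on $(0,\pi)$, which has the same zeros as $\sin kx_1$. By separation of variables, the first $N$ nodal sets of $V_1$ and $V_2$ agree for small $\varepsilon$. Moreover, the infinitely many product eigenfunctions with $k=1$ have the same nodal sets for both potentials. Thus an arbitrary infinite set $J$ is not sufficient in Theorem \ref{uniq}.

\section{Conclusion}\label{con}

The nodal sets of the eigenfunctions determine the density and the potential in \eqref{main}, up to the transformation $(\rho,V)\mapsto(a\rho,V+b\rho)$, on every bounded domain and every connected closed manifold. For potentials on smooth Euclidean domains, the first $N$ nodal sets give a stability estimate with a decaying tail, and a convergent reconstruction.

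Several questions are left open. The data term in \eqref{stab1} is of H\"older type, and we do not claim that its exponents are optimal. We do not know whether every index set of positive density is sufficient in Theorem \ref{uniq}. The method does not recover an unknown anisotropic metric. It also does not apply to the biharmonic operator $\Delta^2+V$, because Lemma \ref{green}(i) is specific to second order equations.

\end{document}
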